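\documentclass[12pt,leqno]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\def\AA{\mathbb{A}} \def\CC{\mathbb{C}} \def\FF{\mathbb{F}}
\def\GG{\mathbb{G}} \def\PP{\mathbb{P}} \def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\Dc{\mathcal{D}} \def\Ec{\mathcal{E}} \def\Fc{\mathcal{F}}
\def\Ic{\mathcal{I}} \def\Jc{\mathcal{J}} \def\Lc{\mathcal{L}}
\def\Mc{\mathcal{M}} \def\Nc{\mathcal{N}} \def\Pc{\mathcal{P}}
\def\on{\operatorname}
\def\Aut{\on{Aut}} \def\Conf{\on{Conf}} \def\Fr{\on{Fr}}
\def\gr{\on{gr}} \def\Hur{\on{Hur}} \def\supp{\on{supp}}
\def\Sym{\on{Sym}} \def\Tor{\on{Tor}} \def\Tors{\on{Tors}}
\def\tr{\on{tr}}
\def\ol{\overline} \def\eps{\varepsilon} \def\oo{\infty}
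\def\pf{\noindent{\sl Proof: }}

\title{Nichols algebras and perverse sheaves.\\
Counting quartic and quintic function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a function field over $\FF_q$ of characteristic greater
than $5$. We count the quartic and the quintic extensions of $K$ with
full Galois group and discriminant of norm $q^n$. The answer is a
finite sum of terms $Q(n)\alpha^n$, with $Q$ a polynomial and $\alpha$
a Weil number of rational weight, plus an error $O(41^nq^{n/2})$. For
large $q$ this is an asymptotic expansion which reaches almost down to
the square root of the main term.

No parametrization of rings is used. The proof rests on the
correspondence between graded bialgebras and perverse sheaves on
symmetric products. It applies to every finite group for which the
elements of index one span a braided vector space with a
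finite-dimensional Nichols algebra.
\end{abstract}

\section{Introduction. The main result}\label{sec:intro}

Let $k=\FF_q$, let $X$ be a smooth projective geometrically connected
curve of genus $\gamma$ over $k$, and let $K=k(X)$. For a place $v$ of
$K$ we put $|v|=q^{\deg v}$.

\paragraph{Secondary terms.}
Denote by $N_d(n)$ the number of isomorphism classes of separable
extensions of $K$ of degree $d$ whose Galois closure has group $S_d$
and whose discriminant has degree $n$. For $d\leq 5$ the leading term
of $N_d(n)$, of order $q^n$, is known from the work of
Datskovsky and Wright \cite{DW} and of Bhargava, Shankar and Wang
\cite{BSW}.

The count of cubic fields has a second term, with exponent $5/6$. Over
$\QQ$ it was conjectured by Roberts and established in \cite{BST,TT};
for function fields see \cite{Zhao,Kural}. Shankar and Tsimerman
\cite{ST} found a second term in the smoothed count of quartic fields
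over $\QQ$. For quintic fields only upper bounds for the remainder seem
to be known.

One would like to know whether the whole remainder, down to the square
root of the main term, is made of finitely many terms of this kind. We
show that it is, up to a loss in the exponent which tends to $0$ as $q$
grows.

\begin{thm}\label{thm:45}
Let $d=4$ or $5$ and let $q$ be prime to $d!$. There are a finite set
$A$ of algebraic numbers and polynomials $Q_\alpha$, $\alpha\in A$,
such that
\[
N_d(n)\,=\,\sum_{\alpha\in A}Q_\alpha(n)\,\alpha^n\,+\,
O\bigl(C_d^{\,n}\,q^{n/2}\bigr),\qquad C_4=25,\quad C_5=41 .
\]
For each $\alpha\in A$ all complex conjugates of $\alpha$ have the same
absolute value $q^\theta$. Here $\theta>1/2$ is a rational number whose
denominator is bounded independently of $K$.
\end{thm}

In terms of the norm $q^n$ of the discriminant, the error is
$O((q^n)^{1/2+\eps})$ as soon as $q\geq 41^{1/\eps}$.

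\paragraph{Nichols algebras.}
Let $G$ be a finite group. An {\em index function} is a class function
$h:G\to\ZZ_{\geq0}$ which vanishes only at $1$ and takes the same value
on all generators of a cyclic subgroup. The basic example is a subgroup
$G\subset S_d$ with $h(g)$ equal to $d$ minus the number of cycles of
$g$. Put $c=h^{-1}(1)$ and $r=|c|$.

Let $V$ be the vector space with basis $x_g$, $g\in c$, and braiding
\[
x_g\otimes x_{g'}\,\longmapsto\,-\,x_{gg'g^{-1}}\otimes x_g .
\]
Its {\em Nichols algebra} $B=\bigoplus B_n$ is the graded bialgebra
generated by $B_1=V$ which has no primitive elements of higher degree.
It is also graded by $G$, with $x_g$ of degree $g$.

When $c$ is the set of transpositions in $S_4$ or $S_5$, the algebra
$B$ is finite-dimensional \cite{FK,MS,Ve}. For $S_d$, $d\geq6$, it is
infinite-dimensional \cite{AAHLRV}. So finiteness holds in just the
degrees in which rings of rank $d$ have been parametrized. Our theorem
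draws an arithmetic conclusion directly from the finiteness of $B$.

Suppose $q$ is prime to $|G|$. A $G$-torsor $\rho$ over a completion
$K_v$ is tame, and we write $h(\rho)$ for the value of $h$ on a
generator of its inertia group. For a torsor $P$ over $K$ put
$h(P)=\sum_v h(P_v)\deg v$. In the basic example this is the degree of
the discriminant.

A {\em family of local conditions} is a collection $\Lambda=(\Lambda_v)$
of sets of isomorphism classes of torsors over the fields $K_v$. We
require that, for $v$ outside a finite set $T$, the set $\Lambda_v$
contain all $\rho$ with $h(\rho)\leq1$. Let $N_\Lambda(n)$ be the
number of continuous surjections $\on{Gal}(K^{\rm sep}/K)\to G$ whose
torsor $P$ satisfies $h(P)=n$ and $P_v\in\Lambda_v$ for all $v$. The
following result is proved at the end of Section \ref{sec:sieve}.

\begin{thm}\label{thm:main}
Suppose that $B_n=0$ for $n>\nu$ and that $q$ is prime to $|G|$. Put
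$C=\max(4r,\,2\sqrt{|G|}\,)$. There is a finite set $A$ of algebraic
numbers, depending only on $K,G,h$, with the following properties.

\smallskip
(a) For every $\Lambda$ there are polynomials $Q_\alpha$ such that, for
every $\eps>0$,
\[
N_\Lambda(n)\,=\,\sum_{\alpha\in A}Q_\alpha(n)\,\alpha^n\,+\,
O\Bigl((2|G|^2)^{\deg T}\,(C+\eps)^n\,q^{n/2}\Bigr).
\]
The degrees of the $Q_\alpha$ and the implied constant are bounded
independently of $\Lambda$.

\smallskip
(b) All complex conjugates of an element $\alpha\in A$ have the same
absolute value $q^\theta$, where $\theta>1/2$ is rational with
denominator at most $2\nu|G|^2$.
\end{thm}

\begin{rem}
The transpositions in a group $G\subset S_d$ generate a product of
symmetric groups, and $B$ is the tensor product of their Nichols
algebras \cite[Thm.~2.2]{Gr}. The theorem applies whenever these
symmetric groups have degree at most $5$. For example, it applies to
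$S_5\wr H$ for any permutation group $H$. The local conditions allowed
include that of having square-free discriminant.
\end{rem}

\paragraph{The simplest example.}
Let $G=\ZZ/2$ and $X=\PP^1$. Then $B$ is the exterior algebra on one
generator. Instead of square-free divisors one first counts all
effective divisors, that is, one takes the constant sheaves on the
spaces $\Sym^n(\PP^1)$. The generating series is $1/(1-t)(1-qt)$.

Now remove a rational point from $\PP^1$. If the sheaves are extended
back by zero, the series is multiplied by $1-t$. If they are extended
by $Rj_*$, it is multiplied by $1-qt$. Remove three points and use both
kinds of extension. The resulting series is $1-t$ or $1-qt$, according
to which kind is used twice. Both are polynomials of degree $\nu=1$,
and the second one determines the pole $t=1/q$.

In general these two polynomials become matrices, indexed by local
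$G$-torsors. Their entries are polynomials because $B$ is
finite-dimensional.

\paragraph{Discussion.}
Kapranov and Schechtman \cite{KS-PROB} identify perverse sheaves on
$\Sym^n(\CC)$ with functors on the $n$th block of the PROB of graded
bialgebras. A graded bialgebra thus gives a perverse sheaf for each
$n$. By their earlier paper \cite{KS-shuffle}, a Nichols algebra gives
intersection cohomology sheaves, and the stalks are its $\Tor$-spaces.
This is the only way in which $B$ enters the proof.

Shuffle algebras were first used to count $G$-extensions by Ellenberg,
Tran and Westerland \cite{ETW}. Homological stability gives leading
terms for large $q$, by Landesman and Levy \cite{LL}, and upper bounds
for secondary terms, by Ma \cite{Ma2}. Such arguments estimate the
unstable cohomology, while Theorem \ref{thm:main} evaluates its
contribution. Chang \cite{Chang} related the cohomology of the Nichols
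algebras of $S_4$ and $S_5$ to Igusa zeta functions.

Several ingredients come from earlier work.
\begin{itemize}
\item Weighting a Dirichlet series by stalks of intersection cohomology
sheaves is an idea of Sawin \cite{Sawin}. For braidings of diagonal
type, Sawin and Whitehead \cite{SW} relate the functional equations and
the rationality of such series to Nichols algebras.
\item The sieve which removes these weights is of the kind used by
Diaconu \cite{Diaconu}.
\item The two extensions across a puncture correspond to Verma modules
and their duals in the theory of factorizable sheaves \cite{BFS}.
\item Lemma \ref{lem:middle} is a form of Beilinson's lemma
\cite[Lemma 3.3]{Be}.
\end{itemize}
What we add is a common denominator for the series with arbitrary local
conditions, a bound of Lindel\"of type for their numerators, and a
comparison between places which shows that the poles are Weil numbers.

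The result has three limitations. First, the numbers $1/\alpha$ are
among the roots of polynomials given by a finite computation, but we do
not carry out this computation, and we do not decide which $Q_\alpha$
are non-zero. Second, the error term is useful only when $q>C^2$.
Third, the method says nothing about $S_d$ for $d\geq6$.

\paragraph{Outline of the paper.}
In \S\ref{sec:sheaves} we define intersection cohomology sheaves
attached to $G$-covers of a punctured curve and express their traces as
products of local weights.

In \S\ref{sec:mixed} we extend these sheaves by $Rj_*$ across some
punctures and by zero across the others. The cohomology is then
concentrated in one degree, and we bound its dimension and its weights.

In \S\ref{sec:sieve} we deduce that the weighted series are rational,
study their poles, and sieve out the weights.

\section{Hurwitz sheaves and their local models}\label{sec:sheaves}

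\paragraph{Conventions.}
We keep the hypotheses of Theorem \ref{thm:main} and write
$H(x)=\sum\dim(B_n)x^n$. A torsor always means a $G$-torsor. Sheaves
have coefficients in $\ol\QQ_\ell$, where $\ell\nmid q$, and we
identify this field with $\CC$. For a complex, $\tr(\Fr,-)$ is the
alternating trace of the geometric Frobenius. We use the theory of
weights and of perverse sheaves as in \cite{De,BBD}. For a complex
number $t$ we always put
\[
x\,=\,q^{1/2}|t| .
\]

For a finite extension $k'$ of $k$ let $\Pc(k')$ be a set of
representatives of the isomorphism classes of torsors over $k'((z))$.
These classes correspond to conjugacy classes of pairs $(g,\varphi)$ in
$G$ with $\varphi g\varphi^{-1}=g^{|k'|}$. Hence
\begin{equation}\label{eq:mass}
|\Pc(k')|\leq|G|^2,\qquad
\sum_{\rho\in\Pc(k')}\frac1{|\Aut\rho|}\,\leq\,|G| .
\end{equation}
We fix a uniformizer at each place $v$, so that $K_v=k_v((z))$, and put
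$\Pc_v=\Pc(k_v)$.

\paragraph{The sheaves.}
Let $S$ be a non-empty finite set of places. Put $m=\deg S$ and
$U=X-S$, and choose $\rho=(\rho_v)\in\prod_{v\in S}\Pc_v$. A {\em
framing} of a torsor at a geometric point of $S$ is an isomorphism with
$\rho$ on the punctured disk around this point. A torsor framed at one
point or more has no non-trivial automorphisms.

Let $\Conf_n(U)\subset\Sym^n(U)$ be the space of divisors without
multiple points. It has a finite \'etale cover $\Hur_n(\rho)$, the
Hurwitz scheme. Its geometric fiber at $D$ is the set of isomorphism
classes of torsors on $U-D$ which have inertia in $c$ at each point of
$D$ and are framed at all points of $S$. See \cite[XIII]{SGA1} and
\cite{RW}. Let $\Lc_n(\rho)$ be the direct image of the constant sheaf
on this cover, and put
\[
\Ic_n(\rho)\,=\,j_{!*}\bigl(\Lc_n(\rho)[n]\bigr)[-n].
\]
This is a complex on $\Sym^n(U)$, pure of weight $0$.

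For $\Sigma\subset S$ we extend $\Ic_n(\rho)$ by $Rj_*$ to
$\Sym^n(U\cup\Sigma)$, and then by zero to $\Sym^n(X)$. The result is
denoted $\Ic_n^\Sigma(\rho)$.

\paragraph{Local models.}
Since $|G|$ is prime to $q$, restriction of torsors from $\GG_{m,k'}$
to $k'((z))$ is an equivalence. For $\rho\in\Pc(k')$ let $\rho^\oo$ be
the restriction to $k'((1/z))$ of the extension of $\rho$ to $\GG_m$.

Apply the construction above to $\PP^1_{k'}$. With $S=\{\oo\}$ we get
the complex $\Ic_a(\rho^\oo)$ on $\Sym^a(\AA^1)$. With $S=\{0,\oo\}$,
and the torsor $\sigma$ at $0$, we get
\[
\Mc_a(\sigma,\rho)\,=\,Rj_*\,\Ic_a(\sigma,\rho^\oo),\qquad
j:\Sym^a(\GG_m)\hookrightarrow\Sym^a(\AA^1).
\]
The stalks at the origin define a {\em local weight} and a {\em local
matrix}:
\[
w(\rho;t)=\sum_{a\geq0}\tr\bigl(\Fr,\Ic_a(\rho^\oo)_0\bigr)t^a,\qquad
\Gamma(t)_{\sigma\rho}=\frac1{|\Aut\sigma|}
\sum_{a\geq0}\tr\bigl(\Fr,\Mc_a(\sigma,\rho)_0\bigr)t^a .
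\]
The scheme $\Hur_0(\sigma,\rho^\oo)$ classifies isomorphisms between
$\sigma$ and $\rho$, so $\Gamma(0)=1$. For a place $v$ we write
$w_v(\rho)$ and $\Gamma_v$ for the series formed over $k_v$, with
$t^{\deg v}$ in place of $t$.

\paragraph{Factorization.}
Let $D=\sum n_yy$ be a point of $\Sym^n(X)(\ol k)$. The uniformizers
identify the strict localization of $\Sym^n(X)$ at $D$ with that of
$\prod_y\Sym^{n_y}(\AA^1)$ at the origin. An {\em external product}
near $D$ will mean one with respect to this decomposition.

\begin{prop}\label{prop:fact}
Near $D$ there is an isomorphism of covers, compatible with Frobenius,
\[
\Hur_n(\rho)\,\simeq\,\coprod_P\ \Bigl(\prod_{y\in\supp D}H_y(P)\Bigr)
\Big/\Aut(P).
\]
Here $P$ runs over the torsors on $U_{\ol k}-\supp D$ which are framed
at the points of $S$ outside $\supp D$. The factor $H_y(P)$ is
$\Hur_{n_y}(P_y^\oo)$ if $y\notin S$, and is
$\Hur_{n_y}(\rho_y,P_y^\oo)$ if $y\in S$.
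\end{prop}

\pf Let $\Omega$ be an algebraic closure of the function field of the
strict localization, and let $\tilde D$ be the normalization of the
strict localization in $\Omega$. This is a strictly henselian local
scheme. Let $\Dc\subset X\times\tilde D$ be the universal divisor and
$Y=(U\times\tilde D)-\Dc$. We write $\Tors$ for the groupoid of
torsors, and use the base change theorems for stacks with finite
automorphism groups of invertible order \cite[VII, \S2]{Gi}.

The scheme $Y$ is smooth over $\tilde D$, and $\tilde D$ is normal with
algebraically closed function field. Smooth base change therefore gives
$\Tors(Y_\Omega)=\Tors(Y)$.

Next apply proper base change to the direct image on $X\times\tilde D$
of the stack of torsors on $Y$. Let $X_y$ be the strict localization of
$X\times\tilde D$ at a point $y$ of the closed fiber. We find that a
torsor on $Y$ amounts to the following data:
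\begin{itemize}
\item a torsor $P$ on $U_{\ol k}-\supp D$;
\item for each $y\in\supp D\cup S$, a torsor $Q_y$ on $Y\cap X_y$,
together with an isomorphism between $Q_y$ and $P$ on the punctured
disk of the closed fiber at $y$.
\end{itemize}
If $y\notin\supp D$, then $Q_y$ is determined by $P_y$, by Abhyankar's
lemma, and framing one is the same as framing the other.

Let $y\in\supp D$, and let $\Dc_y$ be the part of $\Dc$ passing through
$y$. Apply the same description to $\AA^1-\Dc_y$ if $y\notin S$, and to
$\GG_m-\Dc_y$ if $y\in S$. A torsor on $\GG_{m,\ol k}$ is determined by
its restriction to the punctured disk at $0$. Hence $Q_y$, with its
isomorphism to $P_y$, is the same as a torsor on $\AA^1_\Omega-\Dc_y$,
resp.\ $\GG_{m,\Omega}-\Dc_y$, framed by $P_y^\oo$ at $\oo$. The
conditions on inertia along $\Dc$, and the framings at points of
$S\cap\supp D$, concern only the $Q_y$.

This gives the required bijection on geometric generic fibers. All the
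identifications are canonical, so the bijection commutes with the
Galois group of $\Omega$ and with Frobenius. It is therefore an
isomorphism of finite \'etale covers. \qed

\medskip
We introduce the weighted generating series
\[
Z(\rho)\,=\,\sum_{P}\frac1{|\Aut P|}\prod_{v\notin S}w_v(P_v)\ \in\
\CC[[t]],
\]
the sum being over torsors $P$ over $K$ with $P_v\simeq\rho_v$ for all
$v\in S$. We regard $Z$ as a tensor with one index $\rho_v$ for each
$v\in S$. The matrix $\Gamma_v$ acts on the index $\rho_v$, and we put
\[
Z^\Sigma\,=\,\Bigl(\prod_{v\in\Sigma}\Gamma_v\Bigr)Z .
\]

\begin{cor}\label{cor:trace}
If $\Sigma\neq S$, then
\[
\sum_n\tr\Bigl(\Fr,R\Gamma\bigl(\Sym^n(X)_{\ol k},
\Ic_n^\Sigma(\rho)\bigr)\Bigr)t^n
\,=\,\Bigl(\prod_{v\in S}|\Aut\rho_v|\Bigr)Z^\Sigma(\rho).
\]
\end{cor}

\pf We use the trace formula. Only rational divisors $D$ disjoint from
$S-\Sigma$ contribute. For these the groups $\Aut(P)$ in Proposition
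\ref{prop:fact} are trivial. The functors $j_{!*}$ and $Rj_*$ commute
with external products, so the stalk at $D$ is a direct sum, over $P$,
of tensor products of stalks of local models.

A summand contributes to the trace only if $P$ and its framing are
defined over $k$. The factors at the geometric points of one place $v$
are permuted cyclically, and contribute the trace of the Frobenius of
$k_v$ on one of them. Finally, a torsor $P$ over $K$ with the
prescribed behavior on $S-\Sigma$ admits
$|\Aut P|^{-1}\prod_{v\in S-\Sigma}|\Aut\rho_v|$ non-isomorphic
framings there. Summing over $D$ gives the formula. \qed

\paragraph{Passage to characteristic zero.}
Lift $X_{\ol k}$ and the points of $S$ to the Witt ring $W$ of $\ol k$.
The covers $\Hur_n(\rho)$ lift as well, since they classify tame
covers. Comparison statements like the next one appear in \cite{Ma1}.

\begin{prop}\label{prop:compare}
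The cohomology spaces of the stalks of $\Ic_n(\rho)$, and the spaces
$H^i_c(\Sym^n(U),\Ic_n(\rho))$, have the same dimensions on the special
fiber and on the geometric generic fiber.
\end{prop}

\pf Let $\Jc$ be the analogous intermediate extension on $U^n$. Then
$\Ic_n$ is the $S_n$-invariant part of the direct image of $\Jc$. The
comparison maps below are $S_n$-equivariant, so it suffices to treat
$\Jc$.

Let $\pi:Y\to X^n$ be the wonderful compactification of the space of
ordered configurations in $U$ \cite{Li}. It is smooth and proper over
$W$, and its boundary is a relative normal crossings divisor. By
Abhyankar's lemma our local system is, \'etale locally on $Y$, a sum of
products of Kummer sheaves. So its underived direct image $\Nc$ on $Y$
is locally acyclic over $W$, and on each fiber it is the intermediate
extension. Let $\Ec$ be the restriction of $R\pi_*\Nc$ to $U^n$.

The preimage of a diagonal stratum of $U^n$ is a union of open boundary
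strata of $Y$. Each of them is the complement of a relative normal
crossings divisor in a scheme smooth and proper over the diagonal
stratum. Hence the cohomology sheaves of $\Ec$ are lisse along the
diagonal strata.

Denote by $\Psi$ the functor of nearby cycles and by $\eta$ the
geometric generic fiber. By what was just said, the natural map from a
stalk of $\Psi\Ec_\eta$ to a stalk of $\Ec_\eta$ on the same stratum is
an isomorphism. So is the natural map between their cohomology with
compact supports, since $\pi^{-1}(U^n)$ is the complement of some of
the boundary divisors. These maps are functorial. By the decomposition
theorem $\Jc_\eta$ is a direct summand of $\Ec_\eta$, so they are
isomorphisms for $\Jc_\eta$ too.

In particular $\Psi\Jc_\eta$ satisfies the strict support conditions of
an intermediate extension. It satisfies the dual conditions as well,
because $\Psi$ commutes with duality and the local system is self-dual.
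Therefore $\Psi\Jc_\eta$ is the sheaf $\Jc$ of the special fiber. \qed

\paragraph{Stalks and the Nichols algebra.}
We use the following result \cite[\S3.3]{KS-shuffle}. Let $V$ be an
object of an abelian braided monoidal category with exact tensor
product. The perverse sheaf on $\Sym^n(\CC)$ attached to the Nichols
algebra $B$ of $V$ is the intermediate extension of
$(V^{\otimes n}\otimes\on{sgn})[n]$. The cohomology in degree $-i$ of
its stalk at the origin is $\Tor^B_i(\CC,\CC)_n$.

We apply this to our $V$, placed in odd degree in the category of
$G$-graded $G$-modules with the sign rule. Then
$V^{\otimes n}\otimes\on{sgn}$ is the permutation representation of the
braid group on $c^n$, and the $G$-degree is the total monodromy.
Together with Proposition \ref{prop:compare} this gives
\begin{equation}\label{eq:stalk}
\dim H^{n-i}\bigl(\Ic_n(\rho^\oo)_0\bigr)\,=\,
\dim\Tor_i^B(\CC,\CC)_{n,g},
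\end{equation}
where $g$ is the inertia generator of $\rho$.

\begin{prop}\label{prop:weight-fn}
Let $x\leq1/C$. The series $w_v(\rho)$ converges. It equals $1$,
$t^{\deg v}$ or $0$, according as $h(\rho)=0$, $h(\rho)=1$ or
$h(\rho)\geq2$, plus a series divisible by $t^{2\deg v}$ of absolute
value at most $4r^2|v|^{-1}x^{2\deg v}$.
\end{prop}

\pf The terms with $a=0,1$ are read off from the definition. For
$a\geq2$, the bar complex shows that the stalk \eqref{eq:stalk} has
total dimension at most $2^{a-1}r^a$. Since $B$ is generated in degree
one, only $i\geq2$ occurs. By purity the eigenvalues of Frobenius have
absolute value at most $|v|^{(a-2)/2}$. Put $y=x^{\deg v}$, so that
$ry\leq1/4$. The terms with $a\geq2$ contribute at most
\[
|v|^{-1}\sum_{a\geq2}2^{a-1}(ry)^a\,\leq\,4r^2|v|^{-1}y^2.\qquad\qed
\]

\section{Cohomology with mixed boundary conditions}\label{sec:mixed}

\paragraph{Concentration in one degree.}
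Let $\Sigma,\Sigma'$ be disjoint non-empty finite sets of points of
$X_{\ol k}$. Let $E,E'\subset\Sym^n(X)$ be the loci of divisors meeting
$\Sigma$ and $\Sigma'$ respectively.

\begin{lem}\label{lem:middle}
Let $\Fc$ be a perverse sheaf on the complement of $E\cup E'$. Suppose
that near each point of $\Sym^n(X)$ it is a direct summand of a finite
sum of external products. Extend $\Fc$ by $Rj_*$ across $E$, and then
by zero across $E'$. The resulting sheaf has cohomology in degree $0$
only.
\end{lem}

\pf Near any point, $E$ and $E'$ are pulled back from disjoint sets of
factors. By the K\"unneth formula the two extensions can therefore be
performed in either order.

The divisors $E$ and $E'$ are ample, so their complements are affine,
and both extensions preserve perversity. In one order, we are computing
the cohomology with compact supports of a perverse sheaf on the
complement of $E'$. In the other, we are computing the ordinary
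cohomology of a perverse sheaf on the complement of $E$. By Artin's
theorem the first lies in degrees $\geq0$ and the second in degrees
$\leq0$. \qed

\paragraph{Dimensions.}

\begin{prop}\label{prop:dim}
Let $\Sigma$ and $S-\Sigma$ be non-empty. Then $\Ic_n^\Sigma(\rho)$ has
cohomology in degree $n$ only. Its dimension is at most the coefficient
of $x^n$ in
\[
|G|^{2\gamma+m-1}\,H(x)^{2\gamma+m-2}.
\]
In particular the cohomology vanishes for $n>\nu(2\gamma+m-2)$.
\end{prop}

\pf The first statement follows from Proposition \ref{prop:fact} and
Lemma \ref{lem:middle}. Replacing $Rj_*$ by $j_!$ does not change Euler
characteristics \cite{La}. So the dimension is $(-1)^n\chi_n$, where
$\chi_n=\chi_c(\Sym^n(U),\Ic_n(\rho))$. By Proposition
\ref{prop:compare} we may compute $\chi_n$ over $\CC$.

For a $G$-graded space $M$ put $[M]=\sum\dim(M_g)g\in\ZZ[G]$. This
element is central when $M$ is a $G$-graded $G$-module. Put
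\[
b(x)=\sum_n[B_n]x^n,\qquad
e_n=\sum_i(-1)^{n-i}\bigl[\Tor^B_i(\CC,\CC)_n\bigr].
\]
The bar complex shows that $e(x)=\sum e_nx^n$ equals $b(-x)^{-1}$.

Let $g_1,\dots,g_m$ be the monodromies of $\rho$ at the geometric
points of $S$. Define
\[
\kappa\,=\,g_1\prod_{j=2}^m\Bigl(\sum_{f\in G}fg_jf^{-1}\Bigr)\cdot
\Bigl(\sum_{f,f'\in G}[f,f']\Bigr)^{\gamma}.
\]
Its coefficients are non-negative and add up to $|G|^{2\gamma+m-1}$.

Consider a divisor with multiplicities $n_1,\dots,n_s$. Use the
standard presentation of the fundamental group of $U$ with $s$ further
points removed. By Proposition \ref{prop:fact} and \eqref{eq:stalk},
the Euler characteristic of the stalk at this divisor is the
coefficient of $1\in G$ in $\kappa\,e_{n_1}\cdots e_{n_s}$.

The space of ordered configurations of $s$ points in $U$ has Euler
characteristic $s!\binom{\chi(U)}s$. Summing over the strata, we find
that $\sum\chi_nx^n$ is the coefficient of $1\in G$ in
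\[
\kappa\sum_s\binom{\chi(U)}{s}\bigl(e(x)-1\bigr)^s
\,=\,\kappa\,e(x)^{\chi(U)}\,=\,\kappa\,b(-x)^{2\gamma+m-2}.
\]
So $\sum(-1)^n\chi_nx^n$ is the coefficient of $1$ in
$\kappa\,b(x)^{2\gamma+m-2}$. All coefficients of this element are
non-negative, and we bound the coefficient of $1$ by their sum. \qed

\paragraph{Weights.}
The functor $Rj_*$ raises weights, in general by an amount which grows
with $n$. The finiteness of $B$ prevents this growth.

\begin{lem}\label{lem:no-delta}
If $a>\nu$, then no weight-graded piece of the perverse sheaf
$\Mc_a(\sigma,\rho)[a]$ has a geometric summand supported at the
origin.
\end{lem}

\pf Let $\Fc$ be a sheaf on $\Sym^a(\AA^1)$. Restrict it to
$\Sym^a(\AA^1-\{1\})$, and extend by $Rj_*$ across the divisors meeting
$\oo$ and by zero across those meeting $1$. Denote by $\Phi(\Fc)$ the
cohomology of the result.

Consider the three-punctured line, with the torsors $\sigma$ at $0$,
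$\rho^\oo$ at $\oo$ and the trivial torsor at $1$, and take
$\Sigma=\{0,\oo\}$. Forgetting the framing at $1$ shows that
$\Phi(\Mc_a)$ is a direct summand of the cohomology of the
corresponding $\Ic_a^\Sigma$. Proposition \ref{prop:dim}, with
$\gamma=0$ and $m=3$, gives $\Phi(\Mc_a)=0$.

The weight filtration is compatible with external products. By
Proposition \ref{prop:fact}, each $\gr^W_i(\Mc_a[a])$ therefore
satisfies the hypothesis of Lemma \ref{lem:middle}. So all the
$\Phi(\gr^W_i)$ are concentrated in degree $0$. They cannot cancel, and
thus they all vanish. But $\Phi$ does not vanish on a sheaf supported
at the origin. \qed

\begin{prop}\label{prop:weights}
There is a constant $C_0$, independent of $n$, $S$ and $\rho$, such
that the cohomology in Proposition \ref{prop:dim} has weights at most
$n+C_0\deg\Sigma$.
\end{prop}

\pf Up to extension of the finite field there are finitely many sheaves
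$\Mc_a(\sigma,\rho)$ with $a\leq\nu$. Choose $C_0\geq0$ so that for all
of them $\Mc_a[a]$ has weights at most $a+C_0$.

Consider the perverse sheaf $Rj_*\Ic_n[n]$ on $\Sym^n(U\cup\Sigma)$.
Let $Q$ be a geometrically simple summand of its graded piece of weight
$n+e$. For each geometric point $y$ of $\Sigma$ let $a_y$ be the
multiplicity of $y$ in a general divisor $D$ of the support of $Q$.
Near $D$, the sheaf $Q$ is supported on the locus where the $a_y$
points close to $y$ are all equal to $y$.

By Proposition \ref{prop:fact}, near $D$ our graded piece is a sum of
external products. Their factors are sheaves
$\gr^W_{a_y+e_y}(\Mc_{a_y}[a_y])$, with $\sum e_y=e$, and pure sheaves
coming from the points of $U$. For one of these products, each factor
of the first kind must have a summand supported at the origin. Lemma
\ref{lem:no-delta} gives $a_y\leq\nu$, whence $e_y\leq C_0$.

So $Rj_*\Ic_n[n]$ has weights at most $n+C_0\deg\Sigma$. By Deligne's
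theorem the same bound holds for its cohomology with compact supports
in degree $0$. \qed

\medskip
Combining Corollary \ref{cor:trace} with Propositions \ref{prop:dim}
and \ref{prop:weights}, we obtain a bound of Lindel\"of type.

\begin{cor}\label{cor:lindelof}
If $\Sigma$ and $S-\Sigma$ are non-empty, then $Z^\Sigma(\rho)$ is a
polynomial in $t$ of degree at most $\nu(2\gamma+m-2)$, and
\[
|Z^\Sigma(\rho)|\,\leq\,q^{C_0\deg\Sigma/2}\;|G|^{2\gamma+m-1}\,
H(x)^{2\gamma+m-2}\prod_{v\in S}\frac1{|\Aut\rho_v|}.\qquad\qed
\]
\end{cor}

\section{Rationality and the sieve}\label{sec:sieve}

\paragraph{The local matrix is rational.}
Let $k'=\FF_{q^e}$, and take $X=\PP^1_{k'}$ and $S=\{\oo,0,1\}$. We
list local torsors in this order. Define matrices indexed by $\Pc(k')$:
\[
M_e(t)_{\sigma\rho}=\sum_\tau Z^{\{1\}}(\sigma,\rho,\tau),\qquad
M^+_e(t)_{\sigma\rho}=\sum_\tau Z^{\{1,\oo\}}(\sigma,\rho,\tau),
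\]
where $\tau$ runs over the unramified torsors. Put
$\Delta_e(t)=\det M_e^+(t)$.

\begin{prop}\label{prop:gamma}
The entries of $M_e$ and $M^+_e$ are polynomials of degree at most
$\nu$, and $\Delta_e(0)\neq0$. The local matrix over $k'$ satisfies
$\Gamma^{-1}=M_e\,(M_e^+)^{-1}$.
\end{prop}

\pf The first claim is Corollary \ref{cor:lindelof}, applied over $k'$.
By definition $M_e^+=\Gamma M_e$. The matrix $M_e^+(0)=M_e(0)$ counts
torsors on $\GG_m$ with given restrictions at $\oo$ and $0$. Either
restriction determines the torsor, so this matrix has exactly one
non-zero entry in each row and column. \qed

\begin{cor}\label{cor:rational}
Let $v_0$ be a place of degree $e$, and let $S$ contain $v_0$ and at
least one other place. Then $\Delta_e(t^e)Z(\rho)$ is a polynomial. For
$x\leq1/C$ we have
\[
|\Delta_e(t^e)\,Z(\rho)|\,\ll\,\bigl(\tfrac43|G|\bigr)^{\deg S}
\prod_{v\in S}\frac1{|\Aut\rho_v|},
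\]
with an implied constant independent of $S$, $\rho$ and $t$.
\end{cor}

\pf We have $Z=\Gamma_{v_0}^{-1}Z^{\{v_0\}}$. By Proposition
\ref{prop:gamma}, the matrix $\Delta_e(t^e)\Gamma_{v_0}^{-1}$ has
polynomial entries, and it does not depend on $S$. Now apply Corollary
\ref{cor:lindelof} and the inequality $H(x)\leq(1-rx)^{-1}\leq4/3$.
\qed

\paragraph{The poles.}
The place $v_0$ in Corollary \ref{cor:rational} is arbitrary. A pole of
$Z(\rho)$ must therefore be visible at places of every large degree,
and this is a strong restriction.

\begin{prop}\label{prop:weil}
Let $S$ contain at least two places, and let $t_0$ be a pole of
$Z(\rho)$ with $q^{1/2}|t_0|<1/C$. Then $\alpha=1/t_0$ has the property
stated in Theorem \ref{thm:main}(b).
\end{prop}

\pf For every large $e$ there is a place $v\notin S$ of degree $e$. By
definition,
\[
Z(\rho)\,=\,\sum_{\sigma\in\Pc_v}w_v(\sigma)\,Z(\rho,\sigma).
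\]
The $w_v(\sigma)$ are holomorphic at $t_0$ by Proposition
\ref{prop:weight-fn}. So one of the $Z(\rho,\sigma)$ has a pole there.
Corollary \ref{cor:rational}, with $v$ in the role of $v_0$, shows that
\begin{equation}\label{eq:all-e}
\Delta_e(t_0^e)=0\qquad\text{for all large }e.
\end{equation}

Choose $e_0$ with $q^{e_0}\equiv1\bmod|G|$, and let $e=e_0s$. Over
$\FF_{q^{e_0}}((z))$ each $g\in G$ determines a torsor $\rho_g$,
induced from a Kummer torsor. Its automorphism group is the centralizer
of $g$. Every torsor over $\FF_{q^e}((z))$ is the twist of some
$\rho_g$ by an element $\varphi$ of this centralizer. The set of
classes of pairs $(g,\varphi)$ does not depend on $s$, and neither do
the orders of their automorphism groups.

By Corollary \ref{cor:trace}, each coefficient of each entry of $M_e^+$
is thus a fixed linear combination of traces of operators
$\Fr^s\circ\,\phi$. Here $\Fr$ is the Frobenius of $\FF_{q^{e_0}}$ on a
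fixed cohomology space, and $\phi$ is a fixed automorphism of finite
order commuting with $\Fr$. It follows that
\[
\Delta_{e_0s}(t)\,=\,\sum_{j=0}^{\nu|G|^2}\ \sum_\lambda
a_{j,\lambda}\,\lambda^s\,t^j .
\]
The sums are finite, the $a_{j,\lambda}$ do not depend on $s$, and the
$\lambda$ are $q^{e_0}$-Weil numbers of integral weight. Since
$\Delta_e(0)\neq0$, some $a_{0,\lambda_0}$ is non-zero.

Substitute this expression into \eqref{eq:all-e}. Distinct geometric
progressions in $s$ are linearly independent, so the term
$a_{0,\lambda_0}\lambda_0^s$ must cancel against terms with $j\geq1$.
Hence $\lambda\,t_0^{je_0}=\lambda_0$ for some $j\geq1$ and some
$\lambda$, that is, $\alpha^{je_0}=\lambda/\lambda_0$. If this quotient
has weight $i$, then all conjugates of $\alpha$ have absolute value
$q^{i/2j}$. Finally, $i/2j>1/2$ because $|\alpha|>q^{1/2}$. \qed

\paragraph{Removing the weights.}
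Fix a family of local conditions $\Lambda$. For $\rho\in\Pc_v$ put
$u_v(\rho)=t^{h(\rho)\deg v}$ if $\rho\in\Lambda_v$, and $u_v(\rho)=0$
otherwise. The series which counts all torsors, without weights, is
\[
F_\Lambda(t)\,=\,\sum_P\frac1{|\Aut P|}\prod_vu_v(P_v).
\]
Fix two distinct places $v_0,v_1$, independently of $\Lambda$, and let
$e=\deg v_0$.

\begin{prop}\label{prop:sieve}
The series $\Delta_e(t^e)F_\Lambda(t)$ is holomorphic in the disk
$x<1/C$. There it is $O((2|G|^2)^{\deg T})$, uniformly in $\Lambda$.
Every pole of $F_\Lambda$ in this disk is a pole of some $Z(\rho)$ with
$S\supset\{v_0,v_1\}$.
\end{prop}

\pf Let $S_0=T\cup\{v_0,v_1\}$. For $v\notin S_0$ write
$u_v=w_v+\delta_v$. By Proposition \ref{prop:weight-fn}, the series
$\delta_v(\rho)$ is divisible by $t^{2\deg v}$. Since
$|t|^{2\deg v}=|v|^{-1}x^{2\deg v}$, the same proposition gives
\begin{equation}\label{eq:delta}
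|\delta_v(\rho)|\,\leq\,(4r^2+1)\,|v|^{-1}x^{2\deg v}.
\end{equation}
Expanding the product over $v$, we get an identity of formal series
\begin{equation}\label{eq:sieve}
F_\Lambda\,=\,\sum_{S\supset S_0}\ \sum_{\rho\in\prod_{v\in S}\Pc_v}
Z(\rho)\prod_{v\in S_0}u_v(\rho_v)\prod_{v\in S-S_0}\delta_v(\rho_v),
\end{equation}
where $S$ runs over finite sets of places.

Multiply \eqref{eq:sieve} by $\Delta_e(t^e)$. We estimate its terms by
Corollary \ref{cor:rational}, \eqref{eq:mass}, \eqref{eq:delta} and the
inequality $|u_v|\leq1$. The sum of their absolute values is at most a
constant times
\[
\prod_{v\in S_0}|G|\bigl(\tfrac43|G|\bigr)^{\deg v}\ \cdot\
\prod_{v\notin S_0}\Bigl(1+(4r^2+1)\,|G|\,|v|^{-1}
\bigl(\tfrac43|G|x^2\bigr)^{\deg v}\Bigr).
\]
The first product is $O((2|G|^2)^{\deg T})$. In the second we have
$\frac43|G|x^2\leq\frac13$, because $C\geq2\sqrt{|G|}$. There are
$O(q^j)$ places of degree $j$, so the second product is bounded. This
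proves the first two claims.

The series \eqref{eq:sieve} converges uniformly on compact subsets of
the disk which avoid the zeros of $\Delta_e(t^e)$. If none of its terms
has a pole at $t_0$, then by the maximum principle $F_\Lambda$ has no
pole there either. \qed

\paragraph{Proof of Theorem \ref{thm:main}.}
Let $G'\subset G$ be a subgroup. The Nichols algebra of $c\cap G'$ is a
subalgebra of $B$, so everything above applies to $G'$, with the same
bounds $\nu$ and $C$. We impose on a $G'$-torsor the local conditions
$\Lambda$ for the induced $G$-torsor, and denote by $F_{\Lambda,G'}$
the resulting series.

The series $|G'|\,F_{\Lambda,G'}$ counts homomorphisms from the Galois
group to $G'$. By M\"obius inversion on the lattice of subgroups,
\[
\sum_nN_\Lambda(n)\,t^n\,=\,\sum_{G'\subset G}\mu(G',G)\,|G'|\,
F_{\Lambda,G'}(t).
\]
By Proposition \ref{prop:sieve} this function is meromorphic in the
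disk $|t|<1/(Cq^{1/2})$.

Let $A$ consist of the inverses of the poles, in this disk, of all the
series $Z(\rho)$ with $S\supset\{v_0,v_1\}$, for all subgroups $G'$.
This set does not depend on $\Lambda$. It is finite by Corollary
\ref{cor:rational}, and part (b) holds by Proposition \ref{prop:weil}.
The poles of our function lie among the $1/\alpha$, $\alpha\in A$, and
their orders are bounded by the degrees of the polynomials
$\Delta_e(t^e)$.

To prove (a), choose a radius $R$ with
\[
\frac1{(C+\eps)q^{1/2}}<R<\frac1{Cq^{1/2}},
\]
so close to the upper limit that the circle $|t|=R$ encloses all zeros
of the polynomials $\Delta_e(t^e)$ lying in the disk. Apply Cauchy's
formula on this circle. The residues at the points $1/\alpha$ give the
terms $Q_\alpha(n)\alpha^n$. By Proposition \ref{prop:sieve} the
integral over the circle is $O((2|G|^2)^{\deg T}R^{-n})$. \qed

\paragraph{Proof of Theorem \ref{thm:45}.}
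Take $G=S_d$, let $h(g)$ be $d$ minus the number of cycles of $g$, and
impose no local conditions. All ramification is tame, so $h(P)$ is the
degree of the discriminant. Each extension counted by $N_d(n)$
corresponds to exactly $d!$ surjections onto $S_d$.

The set $c$ consists of the transpositions. By \cite{Ve}, the algebra
$B$ has the same Hilbert series as a quotient of the Fomin--Kirillov
algebra, which is finite-dimensional for $d\leq5$ \cite{FK}. We have
$r=6$ and $C=24$ for $d=4$, and $r=10$ and $C=40$ for $d=5$. It remains
to apply Theorem \ref{thm:main} with $\eps=1$. \qed

\end{document}
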